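\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{Global well-posedness beyond the cubic power\\ for the nonlinear Schr\"odinger equation\\ on generic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the defocusing nonlinear Schr\"odinger equation on a closed Riemannian manifold of dimension three. Outside a few special geometries, global well-posedness has been known only for nonlinearities of at most cubic growth. Here we pass this threshold on every closed three-manifold, for typical metrics of finite smoothness. Given $k\ge6$, we perturb an arbitrary smooth metric by a random conformal factor close to $1$ in $C^k$. We first prove that, almost surely, the $L^4$ Strichartz estimate of Burq, G\'erard and Tzvetkov improves by a power of the frequency. We deduce global well-posedness in the energy space, with unconditional uniqueness, for all powers $3\le p<3+\frac1{5(k+2)}$. For the same powers, all strong solutions are global when the metric is generic in $C^k$ in the sense of Baire. For generic $C^\infty$ metrics this holds for nonlinearities of growth $|u|^{3+o(1)}$.

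\medskip\noindent
\textbf{MSC 2020:} 35Q55, 35R01, 35R60, 58J35.
\end{abstract}

\section{Introduction}

The nonlinear Schr\"odinger equation with variable coefficients describes the propagation of wave envelopes in inhomogeneous media. On a closed Riemannian manifold $(M,g)$ of dimension three it reads
\begin{equation}\label{nls}
iu_t+\Delta_gu=f(u)\quad\text{in }\mathbb R\times M,\qquad u|_{t=0}=u_0,
\end{equation}
and it formally conserves the $L^2$ norm and the energy
\[
E(u)=\int_M\Big(\frac12|\nabla u|^2+F(u)\Big)dv_g .
\]
The model case is $f(u)=|u|^{p-1}u$, with $F(u)=|u|^{p+1}/(p+1)$. For $p<5$ the energy is subcritical, so one expects global well-posedness. The difficulty is that waves cannot escape from $M$, and they may focus again and again.

For a general smooth metric, the basic result is due to Burq, G\'erard and Tzvetkov \cite{BGT04} (see also \cite{ST}). At frequency $N$, the Euclidean Strichartz estimates hold on time intervals of length $1/N$. Summing over such intervals gives, for instance,
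\begin{equation}\label{bgt}
\|e^{it\Delta_g}\phi\|_{L^4([0,1]\times M)}\le C\|\phi\|_{H^{1/2}}.
\end{equation}
Estimates of this type yield global well-posedness up to $p=3$ and no further. Larger powers have been reached when the spectrum has an explicit arithmetic structure, notably on flat tori \cite{Bo,HTT,IP}, on $\mathbb S^3$ and $\mathbb S^2\times\mathbb S^1$ \cite{BGT05,PTW}, and on Zoll manifolds \cite{He}. In negative curvature the time interval has been enlarged by a factor $\log N$ \cite{BHS}. This is the usual limit of arguments which follow the geodesic flow, and it does not change the admissible powers. As far as we know, on a manifold of general topology no metric was known for which \eqref{nls} is globally well posed for some $p>3$.

Our aim is to show that such metrics exist on every $M$, and that they are typical in each finite smoothness class. For an integer $k\ge6$ we set
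\begin{equation}\label{theta}
\theta=\theta_k=\frac1{5(k+2)}.
\end{equation}
Starting from any smooth metric, we define a random conformal perturbation which is as small as we wish in $C^k$. Almost surely, \eqref{bgt} then holds with $H^{1/2}$ replaced by $H^\sigma$ for any $\sigma>\frac12-\frac\theta4$, and problem \eqref{nls} is globally well posed in $H^1$ for $3\le p<3+\theta$. The exceptional set of metrics depends neither on $f$ nor on the initial datum, which is not random.

The main step is to exclude that a wave of frequency $N$ focused at one point refocuses within time $N^{\theta-1}$. We follow the wave geometrically only for a time shorter than $1/N$. Afterwards we use just two facts: the evolution is unitary, and its generator is monotone in each random parameter. Each parameter acts in one small cell of $M$, and its Fourier dual variable measures the time spent by the wave in that cell. The dual variables are nonnegative and their sum is bounded, so only a few of them are large at once. On the other hand, a wave issued from a point spreads over many cells. This forces most of its pieces to be orthogonal on average.

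Reading the Fourier variables as a record of past interactions is an idea from quantum query complexity \cite{Zh}. Random perturbations have been used to obtain pointwise bounds for eigenfunctions and their deformations, by different methods, in \cite{CJT,ET,IV}. We pass from kernel bounds to Strichartz estimates by a level set argument as in \cite{Bo}. The nonlinear estimate is a normal form computation, related to the modified energies of \cite{OV,PTV}.

The paper is organized as follows. Section 2 contains the assumptions, the notion of solution and the random metrics. In Section 3 we derive the short-time estimates for metrics of class $C^6$. The improved Strichartz estimate is proved in Section 4 (Theorem \ref{str}), and well-posedness in the energy space in Section 5 (Theorem \ref{wp}). Section 6 deals with metrics which are generic in the sense of Baire (Theorem \ref{gen}).

We stress what is left open. Our results do not cover every metric, and they remain far from $p=5$. We have not optimized the constants in \eqref{theta}, but the decay of $\theta_k$ as $k\to\infty$ is inherent in the method. For this reason, in the $C^\infty$ class we treat any growth $|u|^{3+o(1)}$ but no fixed power $p>3$.

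\section{Preliminaries}

\textit{Notation and functional spaces.} We fix a smooth closed connected three-manifold $M$ and a smooth metric $g_0$ on it. Given a metric $g$ of class at least $C^2$, we write $H=-\Delta_g$. This is a nonnegative self-adjoint operator on $L^2(M,dv_g)$ with domain $H^2(M)$. The $L^2$ norm and the corresponding operator norm are denoted by $\|\cdot\|$. For $\operatorname{Re}z>0$ we let $K_z(x,y)=K_z(y,x)$ be the kernel of $e^{-zH}$. We use the standard bounds
\begin{align}
\|e^{-sH}\|_{L^{q_1}\to L^{q_2}}&\le Cs^{-\frac32(\frac1{q_1}-\frac1{q_2})},&&1\le q_1\le q_2\le\infty,\label{heat}\\
\|\nabla e^{-sH}\|_{L^q\to L^q}&\le C_qs^{-1/2},&&1<q<\infty,\label{grad}
\end{align}
for $0<s\le1$. See \cite{Da} for \eqref{heat}. Estimate \eqref{grad} follows from the analyticity of the semigroup in $L^q$, elliptic $W^{2,q}$ regularity and interpolation.

For a real number $N\ge2$ we set
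\[
S_N=e^{-H/N^2},\qquad \tau_N=\frac1{N\log N}.
\]
The notation $A\lessapprox B$ means that $A\le C_\varepsilon N^\varepsilon B$ for every $\varepsilon>0$.

\textit{The nonlinearity.} Derivatives on $\mathbb C=\mathbb R^2$ are taken in the real sense. We assume that
\begin{itemize}
\item[(H1)] $f=2\partial_{\bar z}F$, where $F\in C^3(\mathbb C;[0,\infty))$ is radial and $F(0)=0$;
\item[(H2)] $|D^3F(z)|\le C(1+|z|)^{p-2}$ for some $p\in[3,4)$.
\end{itemize}
Then $f(0)=0$, and both $\bar zf(z)$ and $\partial_zf=\frac12\Delta F$ are real. The function $f(z)=|z|^{p-1}z$ satisfies these assumptions.

\textit{Notion of solution.} We distinguish two regularity classes.

\begin{definition}
Let $I$ be an interval and let $u$ satisfy the equation in \eqref{nls} in the sense of distributions on $I\times M$.

(1) We call $u$ an \emph{energy solution} if $u\in L^\infty_{loc}(I;H^1)$.

(2) We call $u$ a \emph{strong solution} if $u\in C(I;H^2)\cap C^1(I;L^2)$.
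\end{definition}

An energy solution has $u_t\in L^\infty_{loc}(I;H^{-1})$. Hence it is continuous in $L^2$ and weakly continuous in $H^1$.

\begin{remark}\label{local}
By the inequality $\|\nabla u\|_{L^4}^2\le C\|u\|_{L^\infty}\|u\|_{H^2}$, we have
\begin{equation}\label{moser}
\|f(u)\|_{H^2}\le C(\|u\|_{L^\infty})\|u\|_{H^2}.
\end{equation}
A contraction argument on a ball of $L^\infty_tH^2$, with the $L^\infty_tL^2$ distance, gives a unique maximal strong solution for each $u_0\in H^2$. By \eqref{moser} and Gronwall's lemma, it exists as long as $\|u(t)\|_{L^\infty}$ stays bounded.
\end{remark}

\textit{Random metrics.} Fix $k\ge6$. For $m\ge1$ let $r_m=2^{-m}$ and choose a maximal $r_m$-separated set $\{x_{m,j}\}_{1\le j\le J_m}$ in $(M,g_0)$. Then $J_m\le C8^m$, the balls $B_{g_0}(x_{m,j},r_m)$ cover $M$, and the concentric balls of radius $3r_m$ have bounded overlap. Choose smooth functions $0\le\chi_{m,j}\le1$, equal to $1$ on $B_{g_0}(x_{m,j},2r_m)$ and supported in $B_{g_0}(x_{m,j},3r_m)$, with $\|\chi_{m,j}\|_{C^l}\le C_lr_m^{-l}$.

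Next, let
\[
h(t)=c\prod_{l\ge1}\frac{\sin(t/(2l^2))}{t/(2l^2)},\qquad\int_{\mathbb R}h^2=1 .
\]
The Fourier transform of $h$ is supported in $[-1,1]$, and $|h(t)|\le C2^{-\sqrt{|t|}/2}$. In particular, $h$ is a Schwartz function. Let $\omega_{m,j}$ be independent random variables with densities $c_mh^2\mathbf 1_{[-m^3,m^3]}$, where $c_m$ is the normalizing constant. Since $c_m\le1+Ce^{-cm^{3/2}}$, we have
\begin{equation}\label{cm}
\sup_m c_m^{J_m}<\infty .
\end{equation}
We define
\begin{equation}\label{metric}
g_\omega=a_\omega^{-1}g_0,\qquad
a_\omega=1+\sum_{m\ge m_0}\delta_m\sum_{j=1}^{J_m}\omega_{m,j}\chi_{m,j},\qquad
\delta_m=m^{-5}r_m^k .
\end{equation}
The $m$-th term has $C^k$ norm at most $Cm^{-2}$. Hence
\begin{equation}\label{close}
\|a_\omega-1\|_{C^k}\le C/m_0\qquad\text{for every }\omega .
\end{equation}
The integer $m_0$ is arbitrary, but so large that $\frac12\le a_\omega\le2$ for every $\omega$.

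\section{Short-time dispersive estimates}

In this section $g$ ranges over a set of metrics which is bounded in $C^6$ and uniformly comparable to $g_0$. All constants are uniform on this set. We use the classical heat parametrix \cite{MP} at complex times.

There is $\rho_0>0$ such that, for every $x\in M$, the normal coordinates $y$ centered at $x$ are defined for $|y|<2\rho_0$ and form a $C^5$ chart with uniform bounds. Let $\rho=d_g(x,\cdot)$, and let $\Theta\in C^4$ be the volume density in these coordinates. Fix a smooth function $\zeta=\zeta(\rho)$ which equals $1$ for $\rho\le\rho_0/2$ and $0$ for $\rho\ge\rho_0$. We set
\begin{equation}\label{W}
G_z=(4\pi z)^{-3/2}e^{-\rho^2/4z},\qquad W_z(x,\cdot)=\zeta\,\Theta^{-1/2}G_z .
\end{equation}
Note that $\|G_z\|\le C(\operatorname{Re}z)^{-3/4}$.

\begin{lemma}\label{par}
Let $N\ge2$, $N^{-2}\le\operatorname{Re}z\le2N^{-2}$ and $|\operatorname{Im}z|\le\tau_N$. Then, for every $x\in M$,
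\[
\|K_z(x,\cdot)-W_z(x,\cdot)\|\le CN^{1/2},\qquad \|K_z(x,\cdot)\|_{L^\infty}\le C|z|^{-3/2}.
\]
\end{lemma}

\begin{proof}
For a function $\alpha(y)$ of class $C^2$ we have
\[
(\partial_z-\Delta_g)(z^l\alpha G_z)=G_z\Big[z^{l-1}\Big(l\alpha+\rho\,\partial_\rho\alpha+\frac{\rho\,\partial_\rho\Theta}{2\Theta}\alpha\Big)-z^l\Delta_g\alpha\Big].
\]
Let
\[
\alpha_0=\Theta^{-1/2}\in C^4,\qquad
\alpha_1(y)=\alpha_0(y)\int_0^1(\alpha_0^{-1}\Delta_g\alpha_0)(\sigma y)\,d\sigma\in C^2,
\]
and put $W'_z=\zeta(\alpha_0+z\alpha_1)G_z$. Where $\zeta=1$, the residual $R_z=(\partial_z+H)W_z'$ equals $-zG_z\Delta_g\alpha_1$. Thus
\[
|R_z|\le C|z||G_z|+C|z|^{-1}|G_z|\mathbf 1_{\{\rho\ge\rho_0/2\}} .
\]
For $0<\sigma\le1$ we have $\operatorname{Re}(1/(\sigma z))\ge c\sigma^{-1}\log^2N$ and $|\sigma z|\ge\sigma N^{-2}$. At the point $\sigma z$, the last term is therefore smaller than any power of $|\sigma z|$, up to a constant. Hence $\|R_{\sigma z}\|\le C|z|N^{3/2}$.

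Since $W'_{\sigma z}\to\delta_x$ as $\sigma\to0$, Duhamel's formula gives
\[
W_z'-K_z(x,\cdot)=z\int_0^1e^{-(1-\sigma)zH}R_{\sigma z}\,d\sigma .
\]
The right-hand side is $O(|z|^2N^{3/2})$ in $L^2$ and, by \eqref{heat}, it is $O(|z|^2N^3)$ in $L^\infty$. Also, $\|W_z'-W_z\|\le C|z|N^{3/2}$. Both claims follow, because $|z|\le C/N$.
\end{proof}

The second bound in Lemma \ref{par}, interpolated with the $L^2$ bound, gives
\begin{equation}\label{disp}
\|S_N^2e^{-itH}\|_{L^{q'}\to L^q}\le C(N^{-2}+|t|)^{-3(\frac12-\frac1q)},\qquad |t|\le\tau_N,\quad 2\le q\le\infty .
\end{equation}

\begin{lemma}\label{short}
For every bounded interval $I$ and every $N\ge2$,
\begin{align}
\|S_Ne^{-itH}\phi\|_{L^{10/3}(I\times M)}&\le C(1+|I|/\tau_N)^{3/10}\|\phi\|,\label{st1}\\
\|S_Ne^{-itH}\phi\|_{L^2(I;L^\infty)}&\le CN^{1/2}(1+|I|/\tau_N)^{1/2}\|\phi\|.\label{st2}
\end{align}
\end{lemma}

\begin{proof}
By subdivision we may assume $|I|\le\tau_N$. We apply the $TT^*$ argument. For \eqref{st1} we use \eqref{disp} with $q=10/3$ and the Hardy--Littlewood--Sobolev inequality. For \eqref{st2} we use \eqref{disp} with $q=\infty$ and Young's inequality, since $\int_{\mathbb R}(N^{-2}+|t|)^{-3/2}dt=4N$.
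\end{proof}

\section{Strichartz estimates on longer time intervals}

In this section we show that, up to a logarithm, the Euclidean $L^4$ estimate persists on intervals which are longer than $1/N$ by a power of $N$.

\begin{theorem}\label{str}
Let $k\ge6$ and $\theta=\theta_k$. For almost every $\omega$, the metric $g=g_\omega$ has the following property. There is a constant $C$ such that, for all $N\ge2$, all $\phi\in L^2$ and all intervals $I$ with $|I|\le N^{\theta-1}$,
\begin{equation}\label{S}
\|S_Ne^{-itH}\phi\|_{L^4(I\times M)}\le C(N\log N)^{1/4}\|\phi\| .
\end{equation}
\end{theorem}

Summing \eqref{S} over time intervals and dyadic spectral pieces gives \eqref{bgt} with $H^\sigma$ in place of $H^{1/2}$, for every $\sigma>\frac12-\frac\theta4$.

The proof rests on an abstract moment bound. For $\omega\in\mathbb R^J$ we write $\mathbf h(\omega)=\prod_jh(\omega_j)$, and we set
\[
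\Sigma_B=\Big\{\xi\in[0,\infty)^J:\ \sum_j\xi_j\le B\Big\}.
\]

\begin{lemma}\label{mom}
Let $B>0$, $\beta\ge4$, and let $M=X_0\cup X_1\cup\dots\cup X_J$ be a measurable partition. Let $b:M\to\Sigma_B$ be measurable, with $b_j\ge\beta$ on $X_j$ for $1\le j\le J$. Let $V$ be an entire function on $\mathbb C^J$, with values in a finite-dimensional subspace of $L^2(M)$, such that
\begin{equation}\label{type}
\|V(\omega+i\eta)\|\le\exp\big(B\max_j\eta_j^+\big),\qquad\omega,\eta\in\mathbb R^J .
\end{equation}
For $\Psi\in L^2(M)$ put
\[
\mathcal A(\omega)=\int_M\Psi\,e^{-i\omega\cdot b}\,V(\omega).
\]
Then, for every integer $q\ge1$,
\[
\int_{\mathbb R^J}|\mathcal A|^{2q}\,\mathbf h^2\,d\omega\le\kappa^q,\qquad
\kappa:=\|\Psi\|_{L^2(X_0)}^2+\frac{4qB}{\beta}\max_{j\ge1}\|\Psi\|_{L^2(X_j)}^2 .
\]
\end{lemma}

\begin{proof}
The support function of $\Sigma_{qB}$ is $qB\max_j\eta_j^+$. By \eqref{type} and the Paley--Wiener--Schwartz theorem \cite[Theorem 7.3.1]{Ho}, each component of the $L^2(M^q)$-valued function $V^{\otimes q}$ is the Fourier transform of a distribution supported in $\Sigma_{qB}$. Writing $\mathbf y=(y_1,\dots,y_q)$, we thus have
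\[
\mathbf h(\omega)V(\omega)^{\otimes q}(\math bf y)=(2\pi)^{-J/2}\int e^{-i\omega\cdot\xi}\,\mathcal V(\xi,\mathbf y)\,d\xi,
\]
where $\mathcal V$ is smooth in $\xi$ and vanishes unless $\xi\in\Sigma_{qB}+[-1,1]^J$. By Plancherel's theorem and \eqref{type} with $\eta=0$, we have $\|\mathcal V\|_{L^2(\mathbb R^J\times M^q)}\le1$. With the same normalization, $\mathbf h\mathcal A^q$ is the Fourier transform of
\[
\mathcal F(\xi)=\int_{M^q}\prod_{l=1}^q\Psi(y_l)\ \mathcal V\Big(\xi-\sum_{l=1}^qb(y_l),\mathbf y\Big)d\mathbf y .
\]

The function $\mathcal F$ vanishes unless $\xi\in\Sigma_{2qB}+[-1,1]^J$. For such $\xi$, the set $\mathcal J(\xi)=\{j:\xi_j\ge\beta-1\}$ has at most $2qB/(\beta-2)\le4qB/\beta$ elements. Suppose that the integrand is nonzero at $\mathbf y$ and that $y_l\in X_j$ for some $l$ and some $j\ge1$. Since $b_j\ge0$ everywhere, we get $\xi_j\ge b_j(y_l)-1\ge\beta-1$. Hence each $y_l$ may be restricted to
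\[
X_0\cup\bigcup_{j\in\mathcal J(\xi)}X_j,
\]
and the integral of $|\Psi|^2$ over this set is at most $\kappa$. By the Cauchy--Schwarz inequality,
\[
|\mathcal F(\xi)|^2\le\kappa^q\int_{M^q}\Big|\mathcal V\Big(\xi-\sum_lb(y_l),\mathbf y\Big)\Big|^2d\mathbf y .
\]
We integrate in $\xi$, translate $\xi$ for each fixed $\mathbf y$, and apply Plancherel's theorem again.
\end{proof}

We now use this lemma to exclude refocusing.

\begin{proposition}\label{ker}
There is a constant $C_0$ such that, almost surely, the heat kernel of $g_\omega$ satisfies
\begin{equation}\label{kb}
|K_{2N^{-2}+it}(x,x')|\le C_0N^{3-3\theta},\qquad x,x'\in M,\quad\tau_N\le|t|\le N^{\theta-1},
\end{equation}
for all sufficiently large $N\in2^{\mathbb N}$.
\end{proposition}

\begin{proof}
Fix a large $N\in2^{\mathbb N}$ and write
\[
s=N^{-2},\qquad\tau=\tau_N,\qquad T=N^{\theta-1}.
\]
Choose $m$ so that $r=r_m$ lies in $(\frac12N^{-5\theta},N^{-5\theta}]$. By \eqref{theta},
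\begin{equation}\label{scale}
2^{-k-2}\le Nr^{k+2}\le1,\qquad N^{-1}\le T\le r .
\end{equation}
We condition on all random variables except those of level $m$, and we drop the index $m$. Thus $\omega=(\omega_1,\dots,\omega_J)$ and $\delta=m^{-5}r^k$. No constant below depends on the conditioning. We also fix $x,x'$ and $t$. By complex conjugation we may assume $\tau\le t\le T$.

Let $\bar a$ be the function in \eqref{metric} with the $m$-th term removed. Set $\bar g=\bar a^{-1}g_0$ and $\bar H=-\Delta_{\bar g}$. Then
\[
g=(1+\mu)^{-1}\bar g,\qquad\mu=\sum_j\omega_j\mu_j,\qquad\mu_j=\delta\chi_j/\bar a\ge0,\qquad\sum_j\mu_j\le C\delta .
\]
In the rest of the proof, norms, gradients and normal coordinates refer to $\bar g$. In Steps 1--3 we assume $|\omega_j|\le m^3$ for all $j$, so that
\begin{equation}\label{mu}
\|\mu\|_{C^l}\le Cr^{k-l},\qquad l=0,1,2 .
\end{equation}

\textit{Step 1. Reduction to an operator which is affine in $\omega$.} Multiplication by $(1+\mu)^{-3/4}$ is a unitary map $U:L^2(dv_g)\to L^2(dv_{\bar g})$. Computing the quadratic form, we find
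\[
UHU^{-1}=L_\omega-\frac34\Delta_{\bar g}\mu+\frac{9|\nabla\mu|^2}{16(1+\mu)},\qquad
L_\omega:=-\operatorname{div}\big((1+\mu)\nabla\big).
\]
By \eqref{mu}, the operator $UHU^{-1}-L_\omega$ is uniformly bounded.

Let $\psi_x=N^{-3/2}W^{\bar g}_s(x,\cdot)$, where the superscript indicates the metric used in \eqref{W}. This function does not depend on $\omega$, and $\|\psi_x\|\le C$. We have $d_g=(1+O(r^k))d_{\bar g}$, and $\zeta\Theta^{-1/2}=1+O(\rho)$ for both metrics. Hence
\[
\|N^{-3/2}UW^g_s(x,\cdot)-\psi_x\|\le C(r^k+N^{-1}).
\]
Lemma \ref{par}, Duhamel's formula and \eqref{scale} now give
\begin{equation}\label{red}
\|N^{-3/2}UK_{s+it'}(x,\cdot)-e^{-it'L_\omega}\psi_x\|\le Cr,\qquad0\le t'\le T .
\end{equation}
The same holds at $x'$. By the semigroup law,
\begin{equation}\label{split}
N^{-3}K_{2s+it}(x,x')=\int_M\big(e^{-i\tau L_\omega}\psi_x\big)\big(e^{-i(t-\tau)L_\omega}\psi_{x'}\big)\,dv_{\bar g}+O(r).
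\end{equation}

\textit{Step 2. The first factor in \eqref{split}.} In normal coordinates $y$ centered at $x$, put
\[
\Phi(y)=\rho^2\int_0^1\mu(\sigma y)\,d\sigma,\qquad\varphi=\rho^2-\Phi,\qquad\alpha=\zeta\Theta^{-1/2},
\]
and consider $Y_z=N^{-3/2}(4\pi z)^{-3/2}\alpha e^{-\varphi/4z}$. A direct computation gives
\[
-(\partial_z+L_\omega)Y_z=N^{-3/2}(4\pi z)^{-3/2}e^{-\varphi/4z}\Big[\frac{\alpha e_2}{16z^2}+\frac{e_1}{4z}-L_\omega\alpha\Big],
\]
where
\[
e_2=(1+\mu)|\nabla\varphi|^2-4\varphi,\qquad
e_1=6\alpha+\alpha L_\omega\varphi-2(1+\mu)\nabla\varphi\cdot\nabla\alpha .
\]
Since $\rho\,\partial_\rho\Phi=\Phi+\rho^2\mu$, the terms of $e_2$ which are linear in $\mu$ cancel, and
\[
e_2=-4\mu\Phi-4\rho^2\mu^2+(1+\mu)|\nabla\Phi|^2=O(\rho^2r^{2k-2}).
\]
For $\rho\le\rho_0/2$, the function $e_1$ vanishes when $\mu=0$, so $e_1=O(r^{k-2})$ there. Both $e_1$ and $L_\omega\alpha$ are bounded on $M$.

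Take $z=s+it'$ with $0\le t'\le\tau$. Then $|e^{-\varphi/4z}|\le\exp(-\rho^2s/(8|z|^2))$. This Gaussian is $O(e^{-c\log^2N})$ for $\rho\ge\rho_0/2$, and it absorbs a factor $\rho^2/|z|^2$ at the cost of $CN^2$. Therefore
\[
\int_0^\tau\|(\partial_z+L_\omega)Y_{z}\|\,dt'\le C\int_0^\tau\Big(N^2r^{2k-2}+\frac{r^{k-2}}{|z|}+1\Big)dt'\le Cr,
\]
by \eqref{scale} and $k\ge6$. Moreover, $\|Y_s-\psi_x\|\le Cr^k$. Duhamel's formula shows that $e^{-i\tau L_\omega}\psi_x=Y_{s+i\tau}+O(r)$ in $L^2$. Finally,
\[
\Big|\frac{\Phi}{s+i\tau}-\frac\Phi{i\tau}\Big|\le Cr^k\log^2N .
\]
We conclude that
\begin{equation}\label{first}
\|e^{-i\tau L_\omega}\psi_x-\Psi e^{-i\omega\cdot b}\|\le Cr,
\end{equation}
where
\[
\Psi=N^{-3/2}W^{\bar g}_{s+i\tau}(x,\cdot),\qquad
b_j(y)=\mathbf 1_{\{\rho<\rho_0\}}\frac{\rho^2}{4\tau}\int_0^1\mu_j(\sigma y)\,d\sigma .
\]
These functions do not depend on $\omega$. They satisfy
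\begin{equation}\label{psib}
\|\Psi\|\le C,\qquad|\Psi|^2\le C\log^3N,\qquad b_j\ge0,\qquad\sum_jb_j\le C\delta N\log N .
\end{equation}

\textit{Step 3. The second factor in \eqref{split}.} Let $\Lambda=N\log N$, and let $\Pi$ be the spectral projection of $\bar H$ on $[0,\Lambda^2]$. We claim that
\begin{equation}\label{second}
\|e^{-i(t-\tau)L_\omega}\psi_{x'}-V(\omega)\|\le Cr,\qquad
V(\omega):=e^{-i(t-\tau)\Pi L_\omega\Pi}\,\Pi\psi_{x'} .
\end{equation}
We compare the Galerkin solution with the projection of an exact solution, as in Sedenko's uniqueness method (see \cite{Se} and \cite[Section 4]{GW}). This requires only an $L^2$ bound on the part removed by $\Pi$.

Let $\phi=N^{-3/2}UK_{s/2}(x',\cdot)$ and $v(t')=e^{-sL_\omega/2}e^{-it'L_\omega}\phi$. Then $\|\phi\|\le C$, and $\|v(0)-\psi_{x'}\|\le Cr$ by Step 1. Duhamel's formula for the quadratic forms gives
\[
\|e^{-sL_\omega/2}-e^{-s\bar H/2}\|\le C\|\mu\|_{L^\infty}\int_0^{s/2}\frac{d\sigma}{\sqrt{\sigma(s/2-\sigma)}}\le Cr^k .
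\]
Since $\|(1-\Pi)e^{-s\bar H/2}\|\le e^{-\frac12\log^2N}$, it follows that $\|(1-\Pi)v(t')\|\le Cr^k$ for all $t'$. The projection of $v$ satisfies
\[
i\partial_{t'}\Pi v=\Pi L_\omega\Pi v+\Pi(L_\omega-\bar H)(1-\Pi)v .
\]
As $L_\omega-\bar H=\mu\bar H-\nabla\mu\cdot\nabla$, the operator $(L_\omega-\bar H)\Pi$ has norm at most $Cr^k\Lambda^2$, and so does its adjoint. For $0\le t'\le T$ we obtain
\[
\|\Pi v(t')-e^{-it'\Pi L_\omega\Pi}\Pi v(0)\|\le CT\Lambda^2r^{2k}\le CN^\theta r^{k-2}\log^2N\le Cr .
\]
This proves \eqref{second}.

\textit{Step 4. The moment bound.} By \eqref{split}, \eqref{first} and \eqref{second},
\begin{equation}\label{KA}
N^{-3}K_{2s+it}(x,x')=\mathcal A(\omega)+O(r),\qquad\mathcal A(\omega)=\int_M\Psi e^{-i\omega\cdot b}V(\omega)\,dv_{\bar g}.
\end{equation}
The matrix $\Pi L_\omega\Pi$ is affine in $\omega$, so $V$ extends to an entire function on $\mathbb C^J$. If $v$ lies in the range of $\Pi$ and solves $i\partial_{t'}v=\Pi L_{\omega+i\eta}\Pi v$, with arbitrary $\omega,\eta\in\mathbb R^J$, then
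\[
\frac12\frac d{dt'}\|v\|^2=\sum_j\eta_j\int_M\mu_j|\nabla v|^2\,dv_{\bar g}\le C\delta\Lambda^2\big(\max_j\eta_j^+\big)\|v\|^2 .
\]
Hence a fixed multiple of $V$ satisfies \eqref{type} with
\[
B=C\delta N^{1+\theta}\log^2N .
\]
By \eqref{psib}, we may also assume that $b$ takes values in $\Sigma_B$.

Let $X_0=\{\rho\le r^{1/2}\}\cup\{\rho\ge\rho_0\}$, and partition its complement into sets $X_j\subset B_{g_0}(x_j,r)$. For $y\in X_j$, consider the last piece, of length $r/2$, of the radial geodesic from $x$ to $y$. It lies in $B_{g_0}(x_j,2r)$, where $\mu_j\ge\delta/2$. Thus
\[
b_j(y)\ge\frac{\rho\,\delta r}{16\tau}\ge\frac{\delta r^{3/2}N}{16}=:\beta .
\]
By \eqref{scale}, $\beta\ge cm^{-5}r^{-1/2}\ge4$ for large $N$. Since $\Psi$ vanishes for $\rho\ge\rho_0$, \eqref{psib} gives
\[
\|\Psi\|_{L^2(X_0)}^2\le Cr^{3/2}\log^3N,\qquad\|\Psi\|_{L^2(X_j)}^2\le Cr^3\log^3N\quad(j\ge1).
\]
Also, $B/\beta\le CN^\theta r^{-3/2}\log^2N$. From Lemma \ref{mom} and \eqref{cm} we deduce
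\[
\mathbb E\,|\mathcal A|^{2q}\le C_q\big(N^\theta r^{3/2}\log^5N\big)^q\le C_q\big(N^{-13\theta/2}\log^5N\big)^q .
\]
We now use Markov's inequality, \eqref{KA} and $r\le N^{-3\theta}$, and we remove the conditioning. For a deterministic constant $C_1$ and every $q\ge1$,
\begin{equation}\label{prob}
\mathbb P\big(|K_{2s+it}(x,x')|>C_1N^{3-3\theta}\big)\le C_q\big(N^{-\theta/2}\log^5N\big)^q .
\end{equation}

\textit{Step 5. Uniformity in $x$, $x'$ and $t$.} By \eqref{heat}, the spectral theorem and the embedding $H^2\hookrightarrow C^{1/2}$, we have
\[
|\partial_tK_{2s+it}(x,x')|\le CN^5,\qquad\|K_{2s+it}(x,\cdot)\|_{C^{1/2}}\le CN^{7/2},
\]
uniformly over all metrics \eqref{metric}. Taking $C_0=C_1+1$, it is thus enough to bound the kernel by $C_1N^{3-3\theta}$ on a deterministic net of mesh $N^{-10}$. Such a net has $O(N^{70})$ points. Choose $q$ with $q\theta/2>71$. By \eqref{prob}, the probability that the bound fails somewhere on the net is $O(N^{-1})$. This is summable over $N\in2^{\mathbb N}$, and the Borel--Cantelli lemma gives the result.
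\end{proof}

\textbf{Proof of Theorem \ref{str}.} Fix $\omega$ for which Proposition \ref{ker} applies. It suffices to treat large $N\in2^{\mathbb N}$. Indeed, for $N'\ge N$ the operator $S_N$ is the product of $S_{N'}$ and a contraction of $L^2$ which commutes with $H$.

Let $\|\phi\|=1$ and $u=S_Ne^{-itH}\phi$. Set
\[
\lambda^2=2C_0N^{3-3\theta},\qquad\mathcal D=\{(t,x)\in I\times M:|u|>\lambda\},\qquad\mathcal Y=\iint_{\mathcal D}|u|^4,
\]
and let $\mathcal G=|u|^2u\mathbf 1_{\mathcal D}$. Then $\|\mathcal G\|_{L^{4/3}}=\mathcal Y^{3/4}$ and $\|\mathcal G\|_{L^1}\le\mathcal Y/\lambda$. By duality,
\[
\mathcal Y^2\le\Big\|\int_IS_Ne^{itH}\mathcal G(t)\,dt\Big\|^2
=\iint_{I\times I}\big(S_N^2e^{-i(t-t')H}\mathcal G(t'),\mathcal G(t)\big)_{L^2}\,dt'dt .
\]
For $|t-t'|\le\tau_N$ we use \eqref{disp} with $q=4$ and Young's inequality, noting that $(N^{-2}+|t|)^{-3/4}$ has norm $2N^{1/2}$ in $L^2(\mathbb R)$. For $|t-t'|>\tau_N$ we use \eqref{kb}. This gives
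\[
\mathcal Y^2\le CN^{1/2}\mathcal Y^{3/2}+\tfrac12\mathcal Y^2,
\]
so $\mathcal Y\le CN$. On the complement of $\mathcal D$, estimate \eqref{st1} yields
\[
\iint_{(I\times M)\setminus\mathcal D}|u|^4\le\lambda^{2/3}\iint_{I\times M}|u|^{10/3}\le CN^{1-\theta}\cdot N^\theta\log N .
\]
Adding the two bounds proves \eqref{S}. \hfill$\square$

\section{Existence and uniqueness of energy solutions}

The arguments of this section are deterministic. They turn the gain in \eqref{S} into well-posedness above the cubic power.

\begin{theorem}\label{wp}
Let $k\ge6$. For almost every $\omega$, the metric $g=g_\omega$ has the following properties, for every $f$ satisfying \emph{(H1)--(H2)} with $p<3+\theta_k$.

(i) For every $u_0\in H^1$, problem \eqref{nls} has a global energy solution $u\in C(\mathbb R;H^1)$, which conserves the $L^2$ norm and the energy. On any interval containing $0$, it is the only energy solution with datum $u_0$.

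(ii) The map $(t,u_0)\mapsto u(t)$ is continuous from $\mathbb R\times H^1$ to $H^1$. Any two solutions satisfy
\[
\|u(t)-v(t)\|\le Ce^{C|t|}\|u_0-v_0\|,
\]
where $C$ depends on the data only through a bound for their $H^1$ norms.

(iii) If $u_0\in H^2$, then $u$ is a global strong solution and $\|u(t)\|_{H^2}\le Ce^{C|t|}$, where $C$ depends on $u_0$ only through a bound for its $H^2$ norm.
\end{theorem}

We fix a metric $g=g_\omega$ satisfying \eqref{S} with $\theta=\theta_k\le\frac1{40}$, and we put
\[
\nu=\frac{p-3}2<\frac\theta2,\qquad p_*=\frac6{p+2}\in\Big(1,\frac65\Big].
\]
Since $\frac1{p_*}=\frac12+\frac{p-1}6$, H\"older's inequality and the embedding $H^1\hookrightarrow L^6$ give
\begin{equation}\label{fb}
\|f(u)-f(v)\|_{L^{p_*}}\le C\|u-v\|,\qquad\|\nabla f(u)\|_{L^{p_*}}\le C
\end{equation}
for $u,v$ in a bounded set of $H^1$. Source terms of this size do not affect the linear estimates, as the next lemma shows.

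\begin{lemma}\label{inh}
Let $|I|\le1$, and let $w\in C(I;L^2)$ solve $iw_t=Hw+R$. Set
\[
\mathcal N=\|w\|_{L^\infty(I;L^2)}+\|R\|_{L^\infty(I;L^{p_*})} .
\]
Then, for all $N\ge2$,
\[
\|S_Nw\|_{L^4(I\times M)}\lessapprox N^{\frac12-\frac\theta4}\mathcal N,\qquad\|S_Nw\|_{L^2(I;L^\infty)}\lessapprox N\mathcal N .
\]
\end{lemma}

\begin{proof}
Let $I'\subset I$ have length at most $N^{\theta-1}$ and left endpoint $t_0$. Write $S_N=S^3$, where $S=S_{\sqrt3N}$. Then
\[
S_Nw(t)=S_Ne^{-i(t-t_0)H}w(t_0)-i\int_{t_0}^tSe^{-itH}\,Se^{it'H}\,SR(t')\,dt' .
\]
By \eqref{S} and \eqref{st2}, the operators $S_Ne^{-itH}$ and $Se^{-itH}$ map $L^2$ into $L^4(I'\times M)$ with norm $\lessapprox N^{1/4}$, and into $L^2(I';L^\infty)$ with norm $\lessapprox N^{(1+\theta)/2}$. By the dual of \eqref{st1}, the map $\mathcal G\mapsto\int_{I'}Se^{it'H}\mathcal G(t')\,dt'$ has norm $\lessapprox N^{3\theta/10}$ from $L^{10/7}(I'\times M)$ to $L^2$.

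We recall the Christ--Kiselev lemma \cite{CK}. If an integral operator in time is bounded from $L^{q_1}$ to $L^{q_2}$, for Banach-valued functions, and $q_1<q_2$, then restricting its kernel to $t'<t$ increases its norm by at most a factor $C(q_1,q_2)$. This applies here, because $\frac{10}7<2$. Moreover, \eqref{heat} gives
\[
N^{3\theta/10}\|SR\|_{L^{10/7}(I'\times M)}\le CN^{\frac{3\theta}{10}}N^{\frac7{10}(\theta-1)}N^{\frac25+\nu}\mathcal N=CN^{\theta+\nu-\frac3{10}}\mathcal N\le C\mathcal N .
\]
Therefore
\[
\|S_Nw\|_{L^4(I'\times M)}\lessapprox N^{1/4}\mathcal N,\qquad\|S_Nw\|_{L^2(I';L^\infty)}\lessapprox N^{(1+\theta)/2}\mathcal N .
\]
We cover $I$ by $O(N^{1-\theta})$ such intervals and add the fourth and second powers, respectively.
\end{proof}

\begin{lemma}\label{apr}
Let $u$ be an energy solution on $I$, with $|I|\le1$ and $\|u\|_{L^\infty(I;H^1)}\le R_0$. Then, with constants depending on $R_0$,
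\[
\|S_Nu\|_{L^\infty(I\times M)}\le CN^{1/2},\qquad\big\|(1+|S_Nu|)^{p-2}\big\|_{L^2(I;L^\infty)}\lessapprox N^\nu .
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{heat} and $H^1\hookrightarrow L^6$. Next, the function $w=N^{-1}HS_Nu$ solves $iw_t=Hw+R$ with $R=N^{-1}HS_Nf(u)$. The spectral theorem gives $\|w\|\le C$. The dual of \eqref{grad}, together with \eqref{fb}, gives $\|R\|_{L^{p_*}}\le C$. By Lemma \ref{inh},
\[
\|HS_N^2u\|_{L^2(I;L^\infty)}\lessapprox N^2 .
\]
We insert this bound in the identity
\[
S_Nu=S_2u+\int_2^N\frac2{L^3}\,HS_{\sqrt2L}^2u\,dL
\]
and obtain $\|S_Nu\|_{L^2(I;L^\infty)}\lessapprox1$. The remaining factor $(1+|S_Nu|)^{p-3}$ is at most $CN^\nu$.
\end{proof}

\begin{proposition}\label{lip}
Let $u,v$ be energy solutions on an interval $I$, with $H^1$ norms bounded by $R_0$. There is $C=C(g,f,R_0)$ such that
\[
\|u(t)-v(t)\|\le Ce^{C|t-t_0|}\|u(t_0)-v(t_0)\|,\qquad t,t_0\in I .
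\]
\end{proposition}

\begin{proof}
By time translation and reversal, it suffices to work on an interval $[0,t_1]\subset I$ with $t_1\le1$, and then iterate. Let $w=u-v$ and $\mathcal M=\max_{[0,t_1]}\|w\|$. We write
\[
R:=f(u)-f(v)=P(u,v)\,w+Q(u,v)\,\bar w,
\]
where $P$ and $Q$ are the averages of $\partial_zf$ and $\partial_{\bar z}f$ over the segment from $v$ to $u$. By (H1)--(H2), $P$ is real, and $Q$ is of class $C^1$ with
\[
|D^lQ(u,v)|\le C(1+|u|+|v|)^{p-1-l},\qquad l=0,1 .
\]
Since $P$ is real, we have
\begin{equation}\label{l2}
\frac12\frac d{dt}\|w\|^2=\operatorname{Im}\int_MQ(u,v)\,\bar w^2 .
\end{equation}

We exploit the oscillation of $\bar w^2$ in time. For $0<s\le\frac14$ we set $N=s^{-1/2}$ and write $u^s=e^{-sH}u=S_Nu$, and similarly $v^s,w^s,R^s$. Define
\[
Q_s=Q(u^s,v^s),\qquad Z(s,t)=\int_MQ_s\,\big(\overline{w^s}\big)^2,\qquad\partial=\partial_s-i\partial_t .
\]
The function $Z$ is locally Lipschitz for $s>0$. As $s\to0$, it converges boundedly to the integral in \eqref{l2}, because $u^s\to u$ and $v^s\to v$ in $L^6$. The first bound in Lemma \ref{apr} gives
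\begin{equation}\label{Z}
|Z(s,t)|\le Cs^{-(p-1)/4}\mathcal M^2\le Cs^{-3/4}\mathcal M^2 .
\end{equation}
The equation for $w$ says that $\partial\,\overline{w^s}=\overline{R^s}$. Hence
\begin{equation}\label{dZ}
\partial Z=\int_M(\partial Q_s)\big(\overline{w^s}\big)^2+2\int_MQ_s\,\overline{w^s}\,\overline{R^s} .
\end{equation}

We estimate both terms after integration over $[0,t_1]$. By \eqref{fb}, Lemma \ref{inh} applies to $w$ with $\mathcal N\le C\mathcal M$. Since $Hu$ and $u_t$ are bounded in $H^{-1}$, we have $\|\partial_su^s\|+\|\partial_tu^s\|\le CN$, and likewise for $v$. Lemma \ref{apr} then gives $\|\partial Q_s\|_{L^2_{t,x}}\lessapprox N^{1+\nu}$. Thus the first term in \eqref{dZ} contributes at most
\[
\|\partial Q_s\|_{L^2_{t,x}}\|w^s\|_{L^4_{t,x}}^2\lessapprox N^{2+\nu-\frac\theta2}\mathcal M^2 .
\]
For the second term, $Q_s$ is bounded in $L^{6/(p-1)}$, while \eqref{heat} and \eqref{fb} give $\|R^s\|_{L^{6/(7-p)}}\le CN^{p-5/2}\mathcal M$. This term contributes at most
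\[
CN^{p-\frac52}\mathcal M\,\|w^s\|_{L^2_tL^\infty_x}\lessapprox N^{\frac32+2\nu}\mathcal M^2 .
\]
Both exponents are smaller than $2$. So there is $\gamma\in(0,\frac14)$ such that
\begin{equation}\label{dZ2}
\int_0^{t_1}|\partial Z(s,t)|\,dt\le Cs^{\gamma-1}\mathcal M^2 .
\end{equation}

Integrating $\partial Z$ over $(0,s_0)\times(0,t_1)$, where $0<s_0\le\frac14$, we get
\[
\int_0^{t_1}Z(0,t)\,dt=\int_0^{t_1}Z(s_0,t)\,dt-i\int_0^{s_0}\big(Z(s,t_1)-Z(s,0)\big)ds-\int_0^{s_0}\!\!\int_0^{t_1}\partial Z\,dt\,ds .
\]
The same identity holds with any smaller time in place of $t_1$. By \eqref{l2}, \eqref{Z} and \eqref{dZ2},
\[
\mathcal M^2\le\|w(0)\|^2+C\big(t_1s_0^{-3/4}+s_0^\gamma\big)\mathcal M^2 .
\]
We choose first $s_0$ and then $t_*$, depending only on $g,f,R_0$, so that the last term is at most $\frac12\mathcal M^2$ for $t_1\le t_*$. Then $\mathcal M^2\le2\|w(0)\|^2$, and iteration gives the claim.
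\end{proof}

\textbf{Proof of Theorem \ref{wp}.} Let $\Pi_n$ be the projection on the first $n$ eigenfunctions of $H$. The Galerkin problem
\[
i\partial_tu^n=Hu^n+\Pi_nf(u^n),\qquad u^n(0)=\Pi_nu_0,
\]
conserves the $L^2$ norm and the energy. Since $F\ge0$, its solutions are global and bounded in $H^1$, with $\partial_tu^n$ bounded in $H^{-1}$. The embedding $H^1\hookrightarrow L^{p+1}$ is compact. Hence a subsequence converges to a global energy solution $u$, with $\|u(t)\|=\|u_0\|$ and $E(u(t))\le E(u_0)$.

Uniqueness and the estimate in (ii) follow from Proposition \ref{lip}. By uniqueness, $u$ coincides with the solution constructed from the datum $u(t)$ at time $t$. Thus $E(u_0)\le E(u(t))$, and the energy is conserved.

Now let $u_{0,n}\to u_0$ in $H^1$ and $t_n\to t$, and let $u_n$ be the corresponding solutions. Then $u_n(t_n)\to u(t)$ in $L^2$, hence also weakly in $H^1$ and strongly in $L^{p+1}$. Conservation of energy gives $\|\nabla u_n(t_n)\|\to\|\nabla u(t)\|$, so the convergence is strong in $H^1$. This proves (i) and (ii).

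If $u_0\in H^2$, then $u$ coincides with the maximal strong solution of Remark \ref{local} as long as the latter exists. Applying Proposition \ref{lip} to $u$ and its time translates, we obtain
\[
\|u_t(t)\|\le Ce^{C|t|}\|u_t(0)\| .
\]
Therefore $Hu=iu_t-f(u)$ is $O(e^{C|t|})$ in $L^{6/p}$. Since $6/p>3/2$, elliptic regularity gives the same bound for $u$ in $L^\infty$. By Remark \ref{local}, the strong solution is global. Using the equation once more, we bound $\|Hu\|$ and obtain (iii). \hfill$\square$

\section{Global regularity for generic metrics}

Finally, we remove the reference to a particular probability measure. For $2\le k\le\infty$, let $\mathrm{Met}^k$ be the set of all Riemannian metrics of class $C^k$ on $M$, with the $C^k$ topology. It is a Baire space.

\begin{theorem}\label{gen}
Let $f$ satisfy \emph{(H1)}, and assume one of the following conditions:

(a) $6\le k<\infty$, and \emph{(H2)} holds for some $p<3+\theta_k$;

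(b) $k=\infty$, and \emph{(H2)} holds for every $p\in(3,4)$.

\noindent Then there is a dense $G_\delta$ subset of $\mathrm{Met}^k$ such that, for every metric in it and every $u_0\in H^2$, problem \eqref{nls} has a unique global strong solution.
\end{theorem}

Condition (b) allows, for instance, $F(z)=|z|^4\exp\big(\log^\sigma(e+|z|^2)\big)$ with any $0<\sigma<1$.

We fix a norm on $H^2(M)$. For $n\ge1$, consider the set of $g\in\mathrm{Met}^2$ such that every datum with $\|u_0\|_{H^2}\le n$ has a strong solution on $[-n,n]$. Let $\mathcal O_n$ be the interior of this set in $\mathrm{Met}^2$.

\begin{lemma}\label{open}
If conclusion (iii) of Theorem \ref{wp} holds for a metric $g$ and the given $f$, then $g\in\mathcal O_n$ for every $n$.
\end{lemma}

\begin{proof}
There is $B_n$ such that every solution $u$ for the metric $g$ with $\|u_0\|_{H^2}\le n$ satisfies $\|u\|_{H^2}+\|u\|_{L^\infty}\le B_n$ on $[-n,n]$. Let $g'$ be close to $g$ in $C^2$, and let $v$ be the maximal strong solution for $g'$ with the same datum.

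Consider a subinterval of $[-n,n]$ containing $0$ on which $\|v\|_{L^\infty}\le B_n+1$. The groups $e^{it\Delta_{g'}}$ are bounded on $H^2$, uniformly in $t$ and $g'$. By \eqref{moser} and Gronwall's lemma, $\|v\|_{H^2}\le C$ on this subinterval, with $C$ independent of $g'$ and $u_0$. Moreover,
\[
(i\partial_t+\Delta_{g'})(v-u)=f(v)-f(u)+(\Delta_g-\Delta_{g'})u .
\]
The $L^2$ estimate for this equation gives $\|v-u\|\le C\|g'-g\|_{C^2}$. By Agmon's inequality,
\[
\|v-u\|_{L^\infty}\le C\|v-u\|^{1/4}\|v-u\|_{H^2}^{3/4}\le C\|g'-g\|_{C^2}^{1/4}.
\]
If $g'$ is close enough to $g$, we obtain $\|v\|_{L^\infty}\le B_n+\frac12$. By continuity and Remark \ref{local}, $v$ exists on all of $[-n,n]$.
\end{proof}

\textbf{Proof of Theorem \ref{gen}.} Each set $\mathcal O_n\cap\mathrm{Met}^k$ is open in $\mathrm{Met}^k$, and every metric in the intersection of these sets has the required property. By Baire's theorem, it suffices to show that each of them is dense. Since smooth metrics are dense, we only need to approximate a given smooth metric $g_0$.

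In case (a), we apply the construction \eqref{metric} to $g_0$ with $m_0$ large. By \eqref{close}, Theorem \ref{wp} and Lemma \ref{open}, this gives elements of $\mathcal O_n$ arbitrarily close to $g_0$ in $C^k$.

In case (b), let $l\ge6$ be any integer. Assumption (H2) holds with $p=3+\theta_l/2$. By case (a), there are elements of $\mathcal O_n\cap\mathrm{Met}^l$ arbitrarily close to $g_0$ in $C^l$. Since $\mathcal O_n$ is open, we may replace them by smooth approximations. As $l$ is arbitrary, $g_0$ belongs to the $C^\infty$ closure of $\mathcal O_n\cap\mathrm{Met}^\infty$. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{BHS} M.~D. Blair, X. Huang and C.~D. Sogge, Strichartz estimates for the Schr\"odinger equation on negatively curved compact manifolds, J. Funct. Anal. 287 (2024).

\bibitem{Bo} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. I. Schr\"odinger equations, Geom. Funct. Anal. 3 (1993), 107--156.

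\bibitem{BGT04} N. Burq, P. G\'erard and N. Tzvetkov, Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds, Amer. J. Math. 126 (2004), 569--605.

\bibitem{BGT05} N. Burq, P. G\'erard and N. Tzvetkov, Multilinear eigenfunction estimates and global existence for the three dimensional nonlinear Schr\"odinger equations, Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 255--301.

\bibitem{CJT} Y. Canzani, D. Jakobson and J. Toth, On the distribution of perturbations of propagated Schr\"odinger eigenfunctions, J. Spectr. Theory 4 (2014), 283--307.

\bibitem{CK} M. Christ and A. Kiselev, Maximal functions associated to filtrations, J. Funct. Anal. 179 (2001), 409--425.

\bibitem{Da} E.~B. Davies, Heat Kernels and Spectral Theory, Cambridge University Press, 1989.

\bibitem{ET} S. Eswarathasan and J. Toth, Averaged pointwise bounds for deformations of Schr\"odinger eigenfunctions, Ann. Henri Poincar\'e 14 (2013), 611--637.

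\bibitem{GW} M. Grasselli and H. Wu, Well-posedness and longtime behavior for the modified phase-field crystal equation, Math. Models Methods Appl. Sci. 24 (2014), 2743--2783.

\bibitem{He} S. Herr, The quintic nonlinear Schr\"odinger equation on three-dimensional Zoll manifolds, Amer. J. Math. 135 (2013), 1271--1290.

\bibitem{HTT} S. Herr, D. Tataru and N. Tzvetkov, Global well-posedness of the energy-critical nonlinear Schr\"odinger equation with small initial data in $H^1(\mathbb T^3)$, Duke Math. J. 159 (2011), 329--349.

\bibitem{Ho} L. H\"ormander, The Analysis of Linear Partial Differential Operators I, 2nd ed., Springer, 1990.

\bibitem{IV} M. Ingremeau and M. Vogel, Improved $L^\infty$ bounds for eigenfunctions under random perturbations in negative curvature, preprint, 2024.

\bibitem{IP} A.~D. Ionescu and B. Pausader, The energy-critical defocusing NLS on $\mathbb T^3$, Duke Math. J. 161 (2012), 1581--1612.

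\bibitem{MP} S. Minakshisundaram and \AA. Pleijel, Some properties of the eigenfunctions of the Laplace-operator on Riemannian manifolds, Canad. J. Math. 1 (1949), 242--256.

\bibitem{OV} T. Ozawa and N. Visciglia, An improvement on the Br\'ezis--Gallou\"et technique for 2D NLS and 1D half-wave equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016), 1069--1079.

\bibitem{PTW} B. Pausader, N. Tzvetkov and X. Wang, Global regularity for the energy-critical NLS on $\mathbb S^3$, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014), 315--338.

\bibitem{PTV} F. Planchon, N. Tzvetkov and N. Visciglia, On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds, Anal. PDE 10 (2017), 1123--1147.

\bibitem{Se} V.~I. Sedenko, Uniqueness of the generalized solution of an initial-boundary value problem in the nonlinear theory of oscillations of shallow shells (Russian), Dokl. Akad. Nauk SSSR 316 (1991), 1319--1322.

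\bibitem{ST} G. Staffilani and D. Tataru, Strichartz estimates for a Schr\"odinger operator with nonsmooth coefficients, Comm. Partial Differential Equations 27 (2002), 1337--1372.

\bibitem{Zh} M. Zhandry, How to record quantum queries, and applications to quantum indifferentiability, in: Advances in Cryptology -- CRYPTO 2019, Springer, 2019, 239--268.

\end{thebibliography}

\end{document}
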